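\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\lm}{\lambda}
\newcommand{\ii}{\mathrm i}
\newcommand{\bj}{\mathbf j}
\newcommand{\tm}{\mathtt m}
\newcommand{\mB}{\mathcal B}
\newcommand{\mD}{\mathcal D}
\newcommand{\mG}{\mathcal G}
\newcommand{\mH}{\mathcal H}
\newcommand{\mR}{\mathcal R}
\newcommand{\mT}{\mathcal T}
\newcommand{\mU}{\mathcal U}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\dist}{\mathrm{dist}}
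\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{\textbf{Wave breaking from small data for \\ quasi-linear perturbations of KdV}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We construct autonomous quasi-linear Hamiltonian perturbations of KdV on the circle for which
arbitrarily small smooth solutions {\it blow up in finite time}. We also show that every smooth invariant
torus of KdV, of any size, survives some arbitrarily small perturbation of this type for which it is
accumulated by initial data that blow up.

\tableofcontents

\section{Introduction and main results}

This paper concerns the formation of singularities for the quasi-linear perturbations of KdV
\be\label{QL}
u_t+u_{xxx}-6uu_x+\mathcal N(u,u_x,u_{xx},u_{xxx})=0\,,\qquad x\in\T:=\R/2\pi\Z\,,
\ee
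with
\[
\mathcal N:=-\pa_x\big[(\pa_u f)(u,u_x)-\pa_x\big((\pa_{u_x}f)(u,u_x)\big)\big]\,,\qquad f\in C^\infty(\R^2,\R)\,.
\]
Equation \eqref{QL} reads $u_t=\pa_x\nabla H(u)$, where
\[
H(u)=\int_\T\frac{u_x^2}{2}+u^3+f(u,u_x)\,dx\,.
\]
We consider it on the Fr\'echet space $C^\infty_0$ of smooth real functions on $\T$ with zero average.
For $f=0$ all solutions are global, and each $u\in C^\infty_0$ lies on a compact invariant torus $\mT(u)$,
the set of potentials with the same actions as $u$. The basic question is whether global regularity
survives the perturbation, at least for small data, or for data close to an invariant torus that persists.

\smallskip

KAM theory answers positively for special data. Kuksin \cite{Kuk} and Kappeler-P\"oschel \cite{KP}
proved that most finite gap tori persist under semilinear perturbations. The quasi-linear case was settled
by Baldi-Berti-Montalto \cite{BBM} for small solutions (see also Giuliani \cite{Giu}) and by
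Berti-Kappeler-Montalto \cite{BKM} for solutions of any size. Infinite dimensional tori have recently been
obtained for related equations in \cite{BGR}, \cite{WY}. For other data the known results hold on bounded
time intervals: see Iandoli \cite{Ian} for the Cauchy problem, and Bernier-Gr\'ebert \cite{BG},
Kappeler-Montalto \cite{KMon}, Huang \cite{Hua} for long time stability under semilinear perturbations.

The possibility of a singularity is pointed out in \cite{BBM} as the reason why quasi-linear KAM
theory is delicate. It is suggested by quasi-linear wave equations, whose small periodic solutions
form shocks (Lax \cite{Lax}, Klainerman-Majda \cite{KlM}). However that mechanism relies on the absence of
dispersion, and the breaking results for weakly dispersive equations, such as \cite{Hur}, start from steep data.
For dispersive equations on tori, small solutions with large high order Sobolev norms have been
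constructed for the $2$-d NLS by Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT} and Chen \cite{Chen}, and
for a fractional quasi-linear NLS by Maspero-Murgante \cite{MM}; see \cite{GHHMP} for the instability of
finite gap tori of the $2$-d NLS. None of these works produces a singularity. To our knowledge it was open
whether the small smooth solutions of \eqref{QL} are always global.

\smallskip

We prove that they are not. Fix $\psi\in C^\infty(\R)$ such that
\[
\psi(r)=\frac1{1-r}\quad\forall r\le\frac9{10}\,,\qquad (r^2\psi(r))''>0\quad\forall r\in\R\,,
\]
and, for smooth functions $a\geq 0$ and $g$ of one variable, consider the density
\be\label{density}
f(u,u_x):=\frac{u_x^2}{2}\big(\psi(a(u)u_x)-1\big)+g(u)\,.
\ee
The coefficient of $u_{xxx}$ in \eqref{QL} is then $1+\pa_{u_x}^2f=\frac12(r^2\psi)''|_{r=a(u)u_x}>0$, so
the dispersion is nondegenerate at every $(u,u_x)\in\R^2$.

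We say that $u_0\in C^\infty_0$ {\it breaks} if, for some $T_*<\infty$, equation \eqref{QL} has a unique
smooth solution on $[0,T_*)\times\T$ with $u(0)=u_0$, and
\[
\sup_{0\le t<T_*}\|u(t)\|_{L^\infty}<\infty\,,\qquad \lim_{t\to T_*^-}\ \min_{x\in\T}u_x(t,x)=-\infty\,.
\]
We denote by $\Br(f)$ the {\it interior} in $C^\infty_0$ of the set of data that break.
Let $\mG$ be the Fr\'echet space of the $g\in C^\infty(\R)$ that vanish at $0$ with all their derivatives.

\begin{theorem}\label{thm:small}
Let $f$ be as in \eqref{density} with $a(u)=u^2$. For every $g$ in a dense $G_\delta$ subset of $\mG$,
every neighborhood of $0$ in $C^\infty_0$ contains a nonempty open set of data that break.
These data can be chosen so that $\sup_{0\le t<T_*}\|u(t)\|_{L^\infty}$ is arbitrarily small.
\end{theorem}

The same phenomenon occurs near tori of any size. Let
\[
M(u):=\max\{v(x):\ v\in\mT(u),\ x\in\T\}\,,
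\]
and, for $c\ge0$, let $\mG_c$ be the space of the smooth functions that vanish on $(-\infty,c]$.

\begin{theorem}\label{thm:large}
Let $c\geq0$, let $a\in\mG_c$ be nondecreasing and positive on $(c,\infty)$, and let $f$ be as in
\eqref{density}. For every $g$ in a dense $G_\delta$ subset of $\mG_c$:

$(i)$ the KdV solutions with $M(u)\le c$ are global solutions of \eqref{QL};

$(ii)$ every $u\in C^\infty_0$ with $M(u)=c$ belongs to the closure of $\Br(f)$ in $C^\infty_0$.
\end{theorem}

Both results follow from Theorem \ref{thm:diff}. We add some comments.
\begin{enumerate}
\item The density of Theorem \ref{thm:small} is $\frac12u^2u_x^3$ plus terms of order at least eight, so it
satisfies the hypotheses of \cite{BBM}. Thus the linearly stable quasi-periodic solutions of \cite{BBM} and open
sets of breaking solutions accumulate together at the origin. In this class of equations no smallness
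condition on the datum, in any Sobolev norm, guarantees global existence.
\item In Theorem \ref{thm:large} the perturbation is as small as we like, with all its derivatives on compact sets,
if $a$ and $g$ are. Any smooth torus of KdV lies in a set $\{M=c\}$. It remains invariant with the same
linearized equation, because $f$ is flat at $u=c$. Thus even a diophantine, linearly stable finite gap torus
can be accumulated by breaking solutions.
\item For $a(u)=u^2$ and $g=0$, equation \eqref{QL} is conjugated to KdV near the origin (Lemma \ref{lem:hodo}) and its
small smooth solutions are global. Hence the blow-up cannot be detected on the Taylor series of $f$.
\item The genericity refers to the flat term $g$. We do not treat generic or analytic densities $f$,
and we do not claim that the breaking data are dense.
\end{enumerate}

We now outline the proof.
\\[2mm]
{\it Hodograph transformation.} An area preserving shear of the $(x,u)$-cylinder turns \eqref{QL} into the
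semilinear equation \eqref{SL}, and the solution breaks when the sheared graph overturns (section \ref{sec:red}).
Hodograph transformations between quasi-linear and semilinear equations are classical, see \cite{CFA}.
It remains to find solutions of \eqref{SL}, with $g$ arbitrarily small, whose slope grows from arbitrarily small to
arbitrarily large values. This is a problem of Arnold diffusion in infinite dimension.
\\[1mm]
{\it Grazing collisions.} In section \ref{sec:path} we choose a path of $d$-gap tori along which energy, momentum
and $M$ are constant, while the slope grows. We take for $g$ a bump of width $\rho$ and height
$\mu=\rho^\kappa$ placed at the level $M$. The solution feels it only when its $d$ phases are almost aligned.
At each such collision the actions receive a kick of size $O(\mu)$, which we steer through the phases
(section \ref{sec:scat}).
\\[1mm]
{\it Long flights.} If $d\gg\kappa$, the time between two collisions can be much longer than $1/\mu$
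(section \ref{sec:arith}). The twist of KdV then converts tiny changes of one kick into arbitrary phases at the next collision.
A PDE has arbitrarily many modes, so $\kappa$ is arbitrary and $g$ is small in $C^\infty$.
This regime is an anti-integrable limit in the sense of \cite{AA}. The use of bumps met at rare times is
inspired by Herman \cite{Her} and Marco-Sauzin \cite{MS}. For unstable elliptic equilibria in finite dimension see
\cite{Dou}, \cite{FPSS}; there the perturbation may be any function on phase space, whereas here it must be
of the form $\int g(u)\,dx$.
\\[1mm]
{\it The normal modes.} For this reason the infinitely many remaining modes are kicked too, and more strongly than the
tangential ones. This is the main difficulty. Each flight can be chosen in a large box of homology classes, and we
show that the normal phases equidistribute as the class varies. Thus some choice makes the next increment of the normal
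$H^2$ energy negligible. The high frequencies are controlled by a modified energy identity, of the kind used in \cite{PTV}.
\\[1mm]
{\it The iteration.} In section \ref{sec:iter} we follow $(d-2)$-dimensional discs of solutions through the collisions, and
select the flights by a probabilistic argument.

\section{Preliminaries}

\subsection{Birkhoff coordinates of KdV}

Let $H^m_0$ be the Sobolev space of real functions on $\T$ with zero average, and let $h^m$ be the space of complex sequences
$z=(z_j)_{j\ge1}$ with $\|z\|_m^2:=\sum j^{2m+1}|z_j|^2<\infty$. We write $e^{\ii\theta}z:=(e^{\ii\theta_j}z_j)$,
$\bj:=(1,2,3,\ldots)$, and $e_j$ for the canonical basis. KdV has the prime integrals
\[
P:=\int_\T\frac{u^2}2\,dx\,,\qquad H_0:=\int_\T\frac{u_x^2}2+u^3\,dx\,,\qquad
E:=\int_\T\frac{u_{xx}^2}2+5uu_x^2+\frac52u^4\,dx\,.
\]
We use the following known facts, rescaled to the period $2\pi$.
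\begin{itemize}
\item[(B1)] (\cite{KP}) There is a map $\Phi$ which is a bi-analytic diffeomorphism $H^m_0\to h^m$ for every integer $m\ge0$. Let $\Psi:=\Phi^{-1}$.
An equation $u_t=\pa_x\nabla\mathcal F(u)$ becomes $\dot z_j=\ii\,\pa_{\bar z_j}(\mathcal F\circ\Psi)$.
The integrals $P,H_0,E$ are analytic functions of the actions $I_j:=|z_j|^2$, and $P=\sum jI_j$.
\item[(B2)] (\cite{KST}, Theorem 1.4) The differential of $\Psi$ at $0$ is
$\Psi_0(z):=\sqrt{2/\pi}\,\mathrm{Re}\sum\sqrt j\,z_je^{\ii jx}$, and $\Psi-\Psi_0:h^m\to H^{m+1}_0$ is analytic.
\item[(B3)] (\cite{KK}, \cite{KMMT}, and \cite{KMol}, Theorems 1.2, 1.3) The function $H_0-\sum j^3I_j$ extends analytically to a neighborhood in $\ell^2$
of the positive cone, and is concave on this cone. In particular the frequencies $\om_j:=\pa_{I_j}H_0$ are such that
$(\om_j-j^3)_j$ is an analytic map with values in $\ell^2$. For a constant $\varkappa>0$, the operator
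$D\om(I)+\varkappa\,\mathrm{Id}$ is compact on $\ell^2$, and vanishes at $I=0$.
\end{itemize}
The KdV flow is $\ph^t(z)=e^{\ii t\om(I)}z$. By (B3) it is smooth on each $h^m$, locally uniformly in $t$.
Since $P$ generates the translations,
\be\label{transl}
\Psi(z)(x)=\Psi(e^{\ii x\bj}z)(0)\,.
\ee
We identify vectors of $\R^d$ with sequences that vanish for $j>d$, and we regard $P,H_0,E,\om$ as functions of $u$, $z$ or $I$, as convenient.

\begin{lemma}\label{lem:max}
For $I\in(0,\infty)^d$, the function $U(\theta,I):=\Psi(e^{\ii\theta}\sqrt I)(0)$, $\theta\in\T^d$, attains its maximum only at
$\theta=0$, and this maximum is nondegenerate.
\end{lemma}

\begin{proof}
Let $\lm_k$ be the periodic and antiperiodic eigenvalues of $-\pa_x^2+u$, which are constant on the torus, and let
$\mu_j\in[\lm_{2j-1},\lm_{2j}]$ be the Dirichlet eigenvalues. The trace formula \cite{MT} gives
$u(0)=\lm_0+\sum_{j\le d}(\lm_{2j-1}+\lm_{2j}-2\mu_j)$. The Dirichlet eigenvalues and their Floquet exponents map the torus
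diffeomorphically onto a product of $d$ ovals, and on the $j$-th oval $\mu_j$ has a unique, nondegenerate minimum
$\lm_{2j-1}$ (\cite{PT}, \cite{KP}). The angles of \cite{KP} are sums of abelian integrals from $\lm_{2j-1}$ to $\mu_j$. So they vanish at the point where $\mu_j=\lm_{2j-1}$ for all $j$.
\end{proof}

For a real sequence $r\in h^1$ set $M(r):=\Psi(r)(0)$. By Lemma \ref{lem:max}, \eqref{transl} and continuity, $M(u)=M(r)$ for
$r_j=|\Phi(u)_j|$. Since $e_j/\sqrt j\rightharpoonup0$ in $h^0$, property (B2) with $m=0$ gives
\be\label{dM}
\pa_{r_j}M(r)=\sqrt{2j/\pi}\,(1+o(1))\qquad\text{as }j\to\infty\,.
\ee

\subsection{The semilinear equation}

For $g\in C^\infty(\R)$ we consider
\be\label{SL}
v_t+v_{xxx}-6vv_x=\pa_x\,g'(v)\,.
\ee
It commutes with translations and preserves the average, $P$, and $H_0+\int g(v)\,dx$.
We use the standard consequences of the energy method (see \cite{Kato}). Smooth data have unique smooth solutions, which
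persist as long as the $H^2$ norm is bounded. They depend continuously on the datum and on $g$, and smoothly on parameters in the datum.
Moreover, for data in a compact subset of $C^\infty_0$ and on a bounded time interval,
\be\label{approx}
\text{the solutions of \eqref{SL} tend to those of KdV in }H^{q+1}\text{ as }\|g\|_{C^{q+5}}\to0\,.
\ee

\begin{lemma}\label{lem:energy} {\bf (Modified energy)}
Let
\[
\mR(v):=\int_\T5\big(g''(v)+vg'''(v)\big)v_x^3-\frac1{24}g^{(5)}(v)v_x^5\,dx\,.
\]
Along a smooth solution of KdV,
\be\label{modE}
dE(v)[\pa_xg'(v)]+\frac56\frac d{dt}\int_\T g''(v)v_x^2\,dx=\mR(v)\,.
\ee
Along a solution of \eqref{SL} the same holds with $\frac56\int g''g'''v_x^3\,dx$ added to the right hand side.
\end{lemma}

\begin{proof}
We have $\nabla E=v_{xxxx}-5v_x^2-10vv_{xx}+10v^3$. Integrating by parts,
\be\label{dE}
dE(v)[\pa_xg'(v)]=\int_\T\frac52g'''v_xv_{xx}^2-\frac14g^{(5)}v_x^5+5vg'''v_x^3\,dx\,.
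\ee
If $v_t=-v_{xxx}+\mathcal V(v)v_x$, then
\[
\frac d{dt}\int_\T g''v_x^2\,dx=\int_\T-3g'''v_xv_{xx}^2+\frac14g^{(5)}v_x^5+g''\mathcal V'v_x^3\,dx\,.
\]
Take $\mathcal V=6v$ and $\mathcal V=6v+g''(v)$ respectively.
\end{proof}

\section{Reduction to a semilinear problem}\label{sec:red}

Let $f$ be as in \eqref{density} and $A(v):=\int_0^va$. To a function $v(y)$ we associate $u(x)$ by
\be\label{hodo}
u\big(y+A(v(y))\big)=v(y)\,.
\ee

\begin{lemma}\label{lem:hodo} {\bf (Hodograph transformation)}
$(i)$ The map \eqref{hodo} is a homeomorphism from $\{v\in C^\infty_0:-1<a(v)v_y<9\}$ onto
$\{u\in C^\infty_0:a(u)u_x<9/10\}$, and it conjugates \eqref{SL} to \eqref{QL}.

$(ii)$ Let $v$ be a smooth solution of \eqref{SL} on $[0,t_1]$ with zero average, such that
\be\label{crit}
\min_{t=0}\,a(v)v_y>-1\,,\qquad \max_{0\le t\le t_1}a(v)v_y<9\,,\qquad\min_{t=t_1}\,a(v)v_y<-1\,,
\ee
where the extrema are also taken over $y\in\T$. Then the image of $v(0)$ belongs to $\Br(f)$, and the corresponding solution $u$ satisfies
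$\sup|u|\le\sup|v|$.
\end{lemma}

\begin{proof}
$(i)$ Let $x=y+A(v)$, $\mathcal J:=\pa x/\pa y=1+av_y$, $p:=u_x=v_y/\mathcal J$. Then $1-ap=1/\mathcal J$, so
$0<\mathcal J<10$ corresponds to $ap<9/10$. The inverse map is given by $y=x-A(u)$, and
$\int u\,dx=\int v\mathcal J\,dy=\int v\,dy$. Differentiating \eqref{hodo} in time gives $u_t=v_t/\mathcal J$. As $\pa_x=\mathcal J^{-1}\pa_y$,
equation \eqref{SL} is equivalent to
\[
u_t=\pa_x\big(-v_{yy}+3u^2+g'(u)\big)\,.
\]
The density of $H$ is $\mathcal L+u^3+g(u)$ with $\mathcal L=\frac{p^2}{2(1-a(u)p)}$. We compute
$\mathcal L_u=\frac12a'pv_y^2$ and $\mathcal L_p=v_y+\frac12av_y^2$. Hence
$\pa_x\mathcal L_p=v_{yy}+\frac12a'pv_y^2$ and $\mathcal L_u-\pa_x\mathcal L_p=-v_{yy}$, which gives \eqref{QL}.

$(ii)$ Let $T_*\in(0,t_1)$ be the first time at which $\min_y\mathcal J=0$. By $(i)$, $u$ is a smooth solution of \eqref{QL} on $[0,T_*)$, and it is unique because
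the solution of \eqref{SL} is. It has the same range as $v$, and
$\min_xa(u)u_x=1-1/\min_y\mathcal J\to-\infty$. Since $a(u)$ is nonnegative and bounded, $u(0)$ breaks. Finally
\eqref{crit} is an open condition on $v(0)$.
\end{proof}

The core of the paper is the following instability result.

\begin{theorem}\label{thm:diff} {\bf (Diffusion)}
Let $v_*\in C^\infty_0$, $M_*:=M(v_*)$, $q\ge1$, $\e>0$ and $R>4\max\{\|v_x\|_{L^\infty}:v\in\mT(v_*)\}$.
There exist a smooth $g$, supported in $(M_*-\e,M_*+\e)$, with $\|g\|_{C^q}<\e$, and a smooth solution $v$ of \eqref{SL} with zero average on an interval $[0,t_1]$, such that

$(i)$ $\|v(0)-v_*\|_{C^q}<\e$;

$(ii)$ $\dist_{H^1}(v(t),\mT(v_*))<\e$ and $\|v_x(t)\|_{L^\infty}<2R$ for all $t\in[0,t_1]$;

$(iii)$ at some point $x_1$, $|v(t_1,x_1)-M_*|<\e$ and $v_x(t_1,x_1)<-R/2$.
\end{theorem}

Its proof occupies sections \ref{sec:path}-\ref{sec:iter}. We first deduce the main results.

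\smallskip\noindent
{\bf Proof of Theorem \ref{thm:small}.}
Let $\mathcal O_n$ be the set of $g\in\mG$ for which \eqref{SL} has a solution satisfying \eqref{crit},
$\|v(0)\|_{C^n}<1/n$ and $\sup|v|<1/n$. It is open. By Lemma \ref{lem:hodo} and Baire's theorem it suffices to prove that it is dense.

The functions $g_0$ that vanish on some interval $[-r,r]$ are dense in $\mG$. Given such a $g_0$, let $v_*:=\Psi(\eta e_1)$ with $\eta>0$ small.
By (B2) the elements of $\mT(v_*)$ are $\sqrt{2/\pi}\,\eta\cos(x+\theta)+O(\eta^2)$ in $C^1$. Apply Theorem \ref{thm:diff} with
$R:=3/M_*^2$, any $q\ge n$ and any sufficiently small $\e$. Then $g\in\mG$ and $|v|\le1.1\,M_*<\min\{r,1/n\}$. In particular $v$ also solves \eqref{SL} with $g_0+g$
in place of $g$. Moreover $v^2v_x<1.21\cdot6<9$ everywhere, $v^2v_x$ is small at $t=0$, and $v^2v_x<-1$ at $(t_1,x_1)$.
Hence $g_0+g\in\mathcal O_n$. \qed

\smallskip\noindent
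{\bf Proof of Theorem \ref{thm:large}.}
Item $(i)$ holds for all $g\in\mG_c$, because $f$ vanishes with all its derivatives on $\{u\le c\}$. For $(ii)$ it suffices to treat a countable dense subset of $\{M=c\}$,
hence, by Baire's theorem, a single $u_*$. Note that \eqref{hodo} fixes $u_*$.
Let $\mathcal O_n$ be the open set of $g\in\mG_c$ for which \eqref{SL} has a solution satisfying \eqref{crit} and $\|v(0)-u_*\|_{C^n}<1/n$.

The functions $g_0$ vanishing on some $(-\infty,c+r]$, $r>0$, are dense in $\mG_c$. By \eqref{dM} there are $v_*$ arbitrarily close to $u_*$ in $C^\infty_0$ with $c<M_*<c+r$.
As $v_*\to u_*$ we have $a(M_*)\to0$, so Theorem \ref{thm:diff} applies with $R:=3/a(M_*)$. For $\e$ small, $g\in\mG_c$ and $v\le M_*+C\e<c+r$.
Since $a$ is continuous and nondecreasing, \eqref{crit} holds. Thus $g_0+g\in\mathcal O_n$, and $\mathcal O_n$ is dense. \qed

\section{The path of actions}\label{sec:path}

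From now on the data of Theorem \ref{thm:diff} are fixed, and $\kappa:=\max\{500,q+10\}$.
Given $d$, the tangential sites are $S:=\{1,\ldots,d\}$. We write $z=(z_S,w)$, where $w=(z_j)_{j>d}$ is the {\it normal} variable, and we set
\[
Q:=(\pa_{I_k}\om_j)_{j,k\in S}\,,\qquad\nu_j:=\om_j-j\om_1\,,\qquad F(z):=E(z_S,w)-E(z_S,0)\,.
\]
A {\it character} is an integer vector $\tm=(\tm_j)_{j>d}$ with $\sum|\tm_j|\in\{1,2\}$. Its frequency is $\Om_\tm:=\sum\tm_j\om_j$.

\begin{proposition}\label{prop:path}
There exist integers $d_0\ge\kappa+2$ and $d\ge\max\{140\kappa,d_0+1\}$, a closed ball $\Lambda\subset\R^d$, and a smooth map
$I:[0,1]\times\Lambda\to(0,\infty)^d$ with the following properties. Each $I(s,\cdot)$ is a diffeomorphism onto its image. The values of
$H_0,P,M$ on the torus with actions $I(s,\lm)$ do not depend on $s$. Moreover, for all $(s,\lm)$:

$(a)$ $|M-M_*|\le\e/2$, and each $v$ on this torus satisfies $\dist_{H^1}(v,\mT(v_*))\le\e/2$ and $\|v_x\|_{L^\infty}\le\frac32R$.
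The function $v=\Psi(\sqrt{I(1,\lm)})$ satisfies $|v(x_1)-M_*|\le\e/2$ and $v_x(x_1)\le-\frac35R$ at some $x_1$.
For some $t_0>1$ independent of $\lm$, $\|\Psi(\ph^{-t_0}\sqrt{I(0,\lm)})-v_*\|_{C^q}\le\e/2$.

$(b)$ For some $c_0>0$ we have $-Q\ge c_0$, and $|\nabla_{I_S}\om_j|\le c_0/4$ for all $j>d$.

$(c)$ $\nu_j>0$ for $j\ge d_0$, and $|\Om_\tm|>1+|(\om_1,\ldots,\om_{d_0})|$ for every character $\tm$.

$(d)$ For $I_S$ close to $I(s,\lm)$, and $w\in h^2$ with $\|w\|_1$ small, $\frac12\|w\|_2^2\le F(z)\le2\|w\|_2^2$.
\end{proposition}

\begin{proof}
{\sc Step 1:} {\it the base point.} We choose a finitely supported $r^0\ge0$, as close as we like to $(|\Phi(v_*)_j|)_j$ in $h^{q+1}$, as follows.
We first truncate this sequence. By (B3) and the analytic Fredholm theorem, $D\om(tI)$ is invertible for all but finitely many $t\in[0,1]$.
So, after a rescaling, $D\om$ is invertible, hence negative definite by concavity. This property is open.
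Next we pick $j_2$ with $\om_{j_2}\ne j_2\om_1$ and make $r_1,r_{j_2}$ positive. By \eqref{dM} there is $j_3$ with $r_{j_3}=0$ and $\pa_{r_{j_3}}M\neq0$.
The Jacobian of $(H_0,P,M)$ with respect to $(r_1,r_{j_2},r_{j_3})$ is then block triangular and invertible.
It remains invertible when $r_{j_3}$ is made positive and small. This defines $r^0$.

Let $\Xi$ be the map which replaces the coordinates $r_1,r_{j_2},r_{j_3}$ by $H_0,P,M$. It is a diffeomorphism on a neighborhood of $r^0$ in the real
space $h^1$. On this neighborhood we may assume that $-D\om\ge c_0>0$ and that these three coordinates are positive.

{\sc Step 2:} {\it the path.} For $N$ large let $\zeta_j:=\sqrt{\pi/2}\,RN^{-1}j^{-3/2}$ if $N<j\le2N$, and $\zeta_j:=0$ otherwise. Then $\|\zeta\|_1=O(N^{-1/2})$.
For $d\ge2N$ and small $\lm\in\R^d$ define
\[
r(s,\lm):=\Xi^{-1}\big(\Xi(r^0)+s\zeta+\lm\big)\,,\qquad I_j(s,\lm):=r_j(s,\lm)^2\,.
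\]
The sequence $r(s,0)-r^0-s\zeta$ has only three nonzero components, which are $O(N^{-1/2})$. By (B2) with $m=1$, uniformly in $\theta$,
\[
\Psi(e^{\ii\theta}r(s,0))=\Psi(e^{\ii\theta}r^0)+s\Psi_0(e^{\ii\theta}\zeta)+O(N^{-1/2})\qquad\text{in }H^2\,.
\]
The first term has slope at most $R/4$. The second has slope at most $R$ and tends to $0$ in $H^1$ as $N\to\infty$. At $x_1:=\pi/(3N)$,
\[
\pa_x\Psi_0(\zeta)(x_1)=-\frac RN\sum_{N<j\le2N}\sin(jx_1)\le-\frac{\sqrt3}2R\,,\qquad\Psi(r^0)(x_1)=M(r^0)+o(1)\,.
\]
We fix $N$ so large that the first two statements of $(a)$ hold, with strict inequalities, at $\lm=0$.

{\sc Step 3:} {\it choice of $d_0,d$.} The curve $r(s,0)$ is now fixed. On it, $\om_j-j^3$ is bounded, so $|\Om_\tm|\ge d^2$ for $d$ large.
Thus $(c)$ holds if we choose $d_0$, and then $d$, large. The operators $D\om+\varkappa\,\mathrm{Id}$ form a compact family of compact symmetric operators, so their
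$j$-th rows tend to $0$ in $\ell^2$, uniformly in $s$. This gives $(b)$ for $d$ large.

For $(d)$, write $\Psi(z_S,w)=\Psi(z_S,0)+\Psi_0(w)+b(w)$, where by (B2) $b$ is analytic from $h^1$ to $H^2$ and $b(0)=0$. Then
\[
F=\|w\|_2^2+\int_\T\Psi_0(w)_{xx}\,b(w)_{xx}\,dx+(\text{linear in }w)+O(\|w\|_1^2)\,.
\]
The linear term vanishes because $F$ is even in $w$. Hence $F=\|w\|_2^2+O(\|w\|_1\|w\|_2)$, with a constant independent of $d$. Since $\|w\|_1\le\|w\|_2/d$, $(d)$ holds for $d$ large.

{\sc Step 4:} {\it choice of $\Lambda$.} All these properties persist for small $\lm$. If $\lm\in(0,\infty)^d$, the support of $r(s,\lm)$ is exactly $S$.
As $Q$ is invertible, we can pick such a small $\lm_0$ for which $\om_S(I(0,\lm_0))$ has rationally independent components.
The backward KdV orbit of $r(0,\lm_0)$ is dense in its torus, so it passes close to $\Phi(v_*)$ in $h^{q+1}$. This defines $t_0$. Finally $\Lambda$ is a small ball centered at $\lm_0$.
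\end{proof}

Near the image of $I$ we define
\[
K:=\mathrm{span}(\om_S,\bj_S)\subset\R^d\,,\qquad V:=Q\,K^\perp\,,\qquad\alpha:=(\nu_j/\nu_d)_{2\le j\le d-1}\in\R^{d-2}\,.
\]
The plane $K$ is spanned by the gradients of $H_0$ and $P$, and $d\alpha[\dot I]=0$ if and only if $Q\dot I\in K$. Since $Q$ is definite,
\be\label{twist}
\R^d=V\oplus K\,,\qquad d\alpha:K^\perp\to\R^{d-2}\text{ is invertible}\,,
\ee
and $(H_0,P,\alpha)$ are local coordinates in the space of the tangential actions.

\section{Non-resonance conditions}\label{sec:arith}

The only remaining small parameter is $\rho$, the inverse of a large integer. We set
\be\label{scales}
\mu:=\rho^\kappa,\quad\delta:=\mu\rho^{7/8},\quad\sigma:=\rho^{200},\quad\gamma:=\rho^{140},\quad J:=\rho^{-8},\quad L:=\mu^{-2},\quad T:=\mu^{-9}.
\ee
Here $\delta$ is the step along the path, $\sigma$ bounds the normal variable, and $T$ is the order of the flight times.
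The constants in $\lesssim$ and $O(\cdot)$ may depend on the objects of section \ref{sec:path}, but not on $\rho$, on $\lm$, or on the step of the iteration. We always assume that $\rho$ is small enough.
We denote by $\|\cdot\|_\Z$ the distance to the integers (for a vector, the maximum over its components), and we put
\[
I^n:=I(n\delta,\lm)\,,\qquad\alpha^n:=\alpha(I^n)\,,\qquad0\le n\le n_*+1\,,\qquad n_*:=\lfloor1/\delta\rfloor-1\,.
\]

\subsection{Choice of the path}

For $j>d$, by \eqref{twist} there is a unique $\beta_j=\beta_j(I)\in\R^d$ such that
\be\label{beta}
\beta_j\cdot\om_S=\om_j\,,\qquad\beta_j\cdot\bj_S=j\,,\qquad\beta_j\cdot Q\dot I=\nabla_{I_S}\om_j\cdot\dot I\quad\forall\dot I\in K^\perp\,.
\ee
By (B3), $\beta_j$ and its first derivatives are $O(j^3)$. Set $\beta_\tm:=\sum\tm_j\beta_j$. Let $\mathcal M$ be the set of the $O(J^2)$ characters supported in $(d,J]$, and
$\mathbb L_b:=(b^{-1}\Z)^{d_0}\times\Z^{d-d_0}$.

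\begin{lemma}\label{lem:lambda}
There is $\lm\in\Lambda$ such that, for all $0\le n\le n_*+1$,
\begin{alignat}{2}
\|k\alpha^n\|_\Z&\ge\rho^{1/12}\qquad&&\forall\,1\le k\le1/\delta\,,\label{dio}\\
\dist(\beta_\tm(I^n),\mathbb L_b)&\ge\gamma&&\forall\,\tm\in\mathcal M\,,\ 1\le b\le1/\rho\,.\label{mel}
\end{alignat}
\end{lemma}

\begin{proof}
The map $\lm\mapsto\alpha^n$ is a submersion. So \eqref{dio} excludes a set of measure $\lesssim\delta^{-2}\rho^{(d-2)/12}$, which tends to $0$.

Fix $\tm,b$, and suppose that $|\beta_\tm-\xi|<\gamma$ at $I(s,\lm)$ for some $\xi\in\mathbb L_b$. Let
$\Delta_\xi:=\Om_\tm-\xi\cdot\om_S$. Since $\pa_sI\in K^\perp$, by \eqref{beta}
\[
\Delta_\xi=(\beta_\tm-\xi)\cdot\om_S\,,\qquad\pa_s\Delta_\xi=(\beta_\tm-\xi)\cdot Q\,\pa_sI\,.
\]
Therefore, for all $s'$ with $|s'-s|\le\sqrt\gamma$, at the point $I(s',\lm)$ we have
\be\label{near}
|\beta_\tm-\xi|\lesssim J^3\sqrt\gamma\ll\rho\,,\qquad|\Delta_\xi|\lesssim J^3\gamma\,.
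\ee
If $|\xi|<1$, then $\xi_j=0$ for $j>d_0$, and \eqref{near} contradicts Proposition \ref{prop:path}$(c)$. Thus $|\xi|\ge1$. By Proposition \ref{prop:path}$(b)$,
$|\nabla\Delta_\xi|\ge c_0|\xi|/2$, while the second derivatives of $\Delta_\xi$ are $O(|\xi|)$.

Divide the space of the actions into cubes of side $\rho J^{-3}$. In each cube only $O(1)$ points $\xi\in\mathbb L_b$ can satisfy the first inequality in \eqref{near}. For each of them
the second inequality defines a set of relative measure $\lesssim\rho^{-1}J^6\gamma$. Hence the pairs $(s',\lm)$ satisfying \eqref{near} for some $\xi$ have measure $\lesssim\rho^{-1}J^6\gamma$.
Each excluded $\lm$ contributes an interval of values of $s'$ of length at least $\sqrt\gamma$. So the excluded $\lm$ have measure $\lesssim\rho^{-1}J^6\sqrt\gamma$.
Summing over $\tm$ and $b$ gives $\rho^{-2}J^8\sqrt\gamma=\rho^4\to0$.
\end{proof}

We fix such a $\lm$, and denote by $c$ the constant value of $M$ along the path.

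\subsection{Free flights}

A vector $l=(l_2,\ldots,l_d)\in\Z^{d-1}$ with $l_d>0$ is {\it free} if $\|kl/l_d\|_\Z>\rho^{1/3}$ for all integers $0<k<l_d$.
For $\alpha\in\R^{d-2}$, with the convention $\alpha_d:=1$, let
\[
\mB(\alpha):=\big\{l\in\Z^{d-1}:\ 0\le l_j-\lfloor T\alpha_j\rfloor<L\,,\ 2\le j\le d\big\}\,.
\]
We call $\alpha$ {\it good} if $\mB(\alpha)$ contains at most $\mu L^{d-1}$ vectors that are primitive and not free.

\begin{lemma}\label{lem:good}
For each $n$, the $\alpha$ with $|\alpha-\alpha^n|\le\delta$ which are not good have measure $\lesssim\mu\,\delta^{d-2}$.
\end{lemma}

\begin{proof}
Let $\eta:=\rho^{1/3}$. The vectors in the boxes under consideration satisfy $T\le l_d<T+L$ and $|l_j-l_d\alpha^n_j|\le2\delta T$.
Fix $l_d$ and $0<k<l_d$. Each $l_j$, $j<d$, ranges in a set of $L'$ consecutive integers, with $4\delta T\le L'\le5\delta T$.
We claim that at most $(\eta^{1/4}L')^{d-2}$ of these vectors are primitive and satisfy $\|kl/l_d\|_\Z\le\eta$.

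This is clear unless, for some $j$, more than $\eta^{1/4}L'$ values of $l_j$ satisfy $\|kl_j/l_d\|_\Z\le\eta$. In that case we use a classical argument of Vinogradov.
Two of these values differ by some $1\le b\le2\eta^{-1/4}$, so that $\varrho:=\|bk/l_d\|_\Z\le2\eta$. If $\varrho>0$, each residue class modulo $b$ contains at most
$(2\varrho L'/b+2)(4\eta/\varrho)$ such values. Thus $\eta^{1/4}L'\le8\eta L'+8b\eta/\varrho$, and in all cases $\varrho\le32\eta^{1/2}/L'$.
Write $bk=pl_d+k'$ with $p\in\Z$ and $|k'|=\varrho\,l_d\le16\eta^{1/2}/\delta$. If $\|kl/l_d\|_\Z\le\eta$, then
\[
\|k'\alpha^n\|_\Z\le b\eta+2\delta|k'|\le34\eta^{1/2}<\rho^{1/12}\,,
\]
so $k'=0$ by \eqref{dio}. Then the reduced denominator $b'$ of $k/l_d$ satisfies $2\le b'\le b<1/\eta$, and it divides all the components of $l$.
So $l$ is not primitive, and the claim follows.

The total number of primitive non-free vectors is therefore $\lesssim LT\rho^{(d-2)/12}(\delta T)^{d-2}$. Each of them belongs to $\mB(\alpha)$ for a set of $\alpha$ of measure at most $(L/T)^{d-2}$.
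By Markov's inequality the measure to be estimated is $\lesssim\mu^{-1}T\rho^{(d-2)/12}\delta^{d-2}$. Finally $\rho^{(d-2)/12}\le\mu^{11}$, because $d\ge140\kappa$.
\end{proof}

\subsection{Equidistribution}

Let $\mB^*(\alpha):=\{l\in\mB(\alpha):\gcd(l_2,\ldots,l_{d_0})=1\}$. Its elements are primitive. We regard $l$ as a vector of $\Z^d$ with $l_1=0$.

\begin{lemma}\label{lem:equi}
Let $|\alpha-\alpha^n|\le\delta$. Then $\#\mB^*(\alpha)\ge L^{d-1}/2$. If $\beta\in\R^d$ satisfies $\beta\cdot\bj_S\in\Z$ and $\dist(\beta,\mathbb L_b)\ge\gamma/2$ for all $1\le b\le1/\rho$, then the average of
$e^{2\pi\ii\beta\cdot l}$ over $\mB^*(\alpha)$ is $O(\mu)$.
\end{lemma}

\begin{proof}
On $\mB(\alpha)$ we have $0<l_{d_0}\lesssim T$. Let $\mB_b$ be the set of $l\in\mB(\alpha)$ such that $b$ divides $l_2,\ldots,l_{d_0}$. Its proportion is at most $(b^{-1}+L^{-1})^{d_0-1}$.
The sum of these proportions over $1/\rho<b\lesssim T$ is $\lesssim\rho^{d_0-2}+TL^{1-d_0}\lesssim\mu$. The sum over $2\le b\le1/\rho$ is less than $1/4$. This proves the first claim.

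By M\"obius inversion it remains to bound the sums of $e^{2\pi\ii\beta\cdot l}$ over $\mB_b$ for $b\le1/\rho$. Since $\beta_1+\sum_{j\ge2}j\beta_j\in\Z$, the hypothesis implies that
either $\|b\beta_j\|_\Z\gtrsim\gamma$ for some $2\le j\le d_0$, or $\|\beta_j\|_\Z\gtrsim\gamma$ for some $j>d_0$. The sum over $\mB_b$ is a product of geometric sums, so it is
$O(L^{d-2}/\gamma)$. The average is thus $O(\mu+(\rho\gamma L)^{-1})=O(\mu)$.
\end{proof}

\section{The scattering map}\label{sec:scat}

Fix $\chi\in C^\infty(\R)$ supported in $[-1,1]$ with $\chi(0)=1$, and define
\be\label{defg}
g(v):=\mu\,\chi\Big(\frac{v-c}\rho\Big)\,,\qquad\text{so that}\quad|g^{(k)}|\lesssim_k\mu\rho^{-k}\,.
\ee
In Birkhoff coordinates the perturbation in \eqref{SL} is $X(z):=d\Phi(v)[\pa_xg'(v)]$, $v=\Psi(z)$.
We say that $z$ {\it collides} if the range of $\Psi(z)$ meets $\supp g$. If $z$ does not collide, then $X(z)=0$.
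For $\theta\in\R^d$ we write $z^n(\theta):=e^{\ii\theta}\sqrt{I^n}$. The {\it reduced angles} $\vartheta_j:=\theta_j-j\theta_1$, $2\le j\le d$, move with speeds $\nu_j$ under the KdV flow.

\subsection{The Melnikov potential}

By Lemma \ref{lem:max} and \eqref{transl},
\be\label{cap}
c-\Psi(z^n(\theta))(x)\gtrsim\dist(\theta+x\bj_S,2\pi\Z^d)^2\,.
\ee
As a consequence:
\be\label{zone}
\text{if }\|z-z^n(\theta)\|_1\le\rho^2\text{ and }z\text{ collides, then }\dist(\vartheta,2\pi\Z^{d-1})\lesssim\sqrt\rho\,.
\ee
Fix $\tau\in(0,1)$, independent of $\rho$, with $\tau|\nu_j|\le1$ for $j\in S$ on the image of $I$, and let
\[
\mU_n:=\big\{z\in h^2:\ \|z-z^n(y)\|_2\le\rho^3\ \text{for some }y\in\R^d,\ |y|\le\rho^{3/4}\big\}\,.
\]
By \eqref{zone}, if $z\in\mU_n$ and $\tau/2\le|t|\le2\tau$, then $\ph^tz$ does not collide. Define
\[
W(z):=\int_{-\tau}^\tau\int_\T g(\Psi(\ph^tz))\,dx\,dt\,.
\]
We denote by $\pa_\theta$ the gradient in the tangential angles.

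\begin{lemma}\label{lem:W}
For $|y|\le\rho^{3/4}$, the symmetric matrix $\mH_n(y):=-\mu^{-1}\pa_\theta^2W(z^n(y))$ vanishes on $K(I^n)$. There is a symmetric $\mH_n$, with kernel $K(I^n)$, uniformly bounded and uniformly positive on $K(I^n)^\perp$, such that
\[
\mH_n(y)=\mH_n+O(\rho^{1/4})\,,\qquad-\pa_\theta W(z^n(y))=\mu\mH_ny+O(\mu\rho)\,.
\]
\end{lemma}

\begin{proof}
By \eqref{transl}, $W(z^n(y))=\iint g(U(y+t\om_S+x\bj_S,I^n))\,dx\,dt$. By \eqref{cap} only $|t|,|x|\lesssim\sqrt\rho$ contribute. So this function of $y$ is locally constant along $K$.
Write $U(\theta,I^n)=c-\mathcal Q(\theta)+O(|\theta|^3)$, with $\mathcal Q$ a positive definite quadratic form. Rescaling $y,t,x$ by $\sqrt\rho$, we get
$W(z^n(\sqrt\rho\,\Theta))=\mu\rho\,(W_0(\Theta)+O(\sqrt\rho))$ in $C^3(|\Theta|\le1)$, where
\[
W_0(\Theta)=\iint_{\R^2}\chi\big(-\mathcal Q(\Theta+t\om_S+x\bj_S)\big)\,dx\,dt=c_n\int_{\mathcal Q_\perp(\Theta)}^\infty\chi(-r)\,dr\,.
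\]
Here $\mathcal Q_\perp(\Theta):=\min_{\Theta+K}\mathcal Q$, and $c_n>0$ is bounded above and below. The lemma follows with $\mH_n:=c_nD^2\mathcal Q_\perp$.
\end{proof}

\subsection{The effect of one collision}

Let $z\in\mU_n$ be {\it smooth}, namely $z\in\cap_mh^m$. Let $v$ be the solution of \eqref{SL} with $v(-\tau)=\Psi(\ph^{-\tau}z)$, and set
\[
Z(t):=\ph^{-t}\Phi(v(t))\,,\qquad\Sigma z:=Z(\tau)\,.
\]
By \eqref{dE}, $\frac d{dt}E(v)=O(\mu\rho^{-5})$ as long as $v$ stays in a fixed ball of $H^2$. Since $E$ and $P$ control the $H^2$ norm, $v$ exists on $[-\tau,\tau]$ and is uniformly bounded in $H^2$.
In particular it lies in a fixed compact subset of $H^1_0$. We have $\dot Z=d\ph^{-t}[X(\Phi(v))]$ and $\|X\|_1\lesssim\mu\rho^{-3}$, whence
\be\label{Zz}
\|Z(t)-z\|_1\lesssim\mu\rho^{-3}\,,\qquad|t|\le\tau\,.
\ee
By \eqref{zone}, the range of $v(\pm\tau)$ does not meet $\supp g$. Hence $\Sigma$ preserves $H_0$ and $P$. For $j\in S$,
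\be\label{Idot}
\frac d{dt}I_j=-\int_\T g'(v)\,\Theta_j(v)\,dx\,,\qquad\Theta_j:=(\pa_{\theta_j}\Psi)\circ\Phi\,,
\ee
and $\Theta_j$ is analytic from $L^2_0$ to itself. Since $\pa_{\theta_j}$ commutes with $\ph^t$, \eqref{Zz} gives
\be\label{kick}
I_S(\Sigma z)=I_S(z)-\pa_\theta W(z)+O(\mu^2\rho^{-5})\,.
\ee
The first order increment of $F$ is
\[
\mD(z):=\int_{-\tau}^\tau\mR(\Psi(\ph^tz))\,dt+\nabla_{I_S}E(I_S,0)\cdot\pa_\theta W(z)\,.
\]
For $\tm\in\mathcal M$, let $w^\tm$ be the monomial of degree $\sum|\tm_j|$ containing $w_j^{\tm_j}$ if $\tm_j>0$ and $\bar w_j^{\,-\tm_j}$ if $\tm_j<0$.

\begin{lemma}\label{lem:D} {\bf (Normal energy)}
$(i)$ For smooth $z,z'\in\mU_n$,
\[
F(\Sigma z)=F(z)+\mD(z)+O(\mu^2\rho^{-9})\,,\quad|\mD(z)|\lesssim\mu\rho^{-5}\,,\quad|\mD(z)-\mD(z')|\lesssim\mu\rho^{-6}\|z-z'\|_1\,.
\]
$(ii)$ We have $\mD(z_S,0)=0$. If $z_S=e^{\ii y}\sqrt{I_S}$ with $|y|\lesssim\rho^{7/8}$ and $|I_S-I^n|\le\sigma$, then for $\|w\|_2\le\sigma$
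\[
\mD(z_S,w)=\sum_{\tm\in\mathcal M}\mD_\tm(z_S)\,w^\tm+O\big(\delta\|w\|_2^2+\mu\rho^{450}\big)\,,\qquad|\mD_\tm(z_S)w^\tm|\lesssim\mu\,.
\]
\end{lemma}

\begin{proof}
The functional $\mR$ involves only $v$ and $v_x$. On bounded sets of $H^2$ its $k$-th differential is $O(\mu\rho^{-5-k})$, and for $k=1,2$ this bound holds for increments measured in $H^1$.
Thus, on a fixed $h^2$-neighborhood of the tori of the path, $d^k\mD=O(\mu\rho^{-5-k})$ for $k\le3$, and for $k=1,2$ the increments may be measured in $h^1$.

$(i)$ We integrate the identity of Lemma \ref{lem:energy} along $v$. The corrector $\int g''v_x^2$ vanishes at $t=\pm\tau$, so
$E(\Sigma z)-E(z)=\int\mR(v(t))\,dt+O(\mu^2\rho^{-5})$. By \eqref{Zz}, replacing $v(t)$ with $\Psi(\ph^tz)$ costs $O(\mu^2\rho^{-9})$. We conclude by \eqref{kick}.

$(ii)$ Integrating \eqref{modE} along the KdV flow we get, for $z\in\mU_n$ with finite support,
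\be\label{Dform}
\mD(z)=\int_{-\tau}^\tau dF(\ph^tz)[X(\ph^tz)]\,dt=-\sum_{j\ge1}\pa_{I_j}F\ \pa_{\theta_j}W\,.
\ee
Since $dF=0$ at $w=0$, we have $\mD(z_S,0)=0$. Taylor's formula gives
$\mD=\mD^{(1)}(w)+\mD^{(2)}(w)+O(\mu\rho^{-8}\sigma^3)$, with $\mD^{(1)}$ linear and $\mD^{(2)}$ quadratic. Let $\Pi$ be the projector on the modes $d<j\le J$.

By \eqref{Dform},
\[
\mD^{(1)}(w)=\int_{-\tau}^\tau2\,\mathrm{Re}\sum_{j>d}\pa_{I_j}E(I_S,0)\,\overline{e^{\ii t\om_j}w_j}\,X_j(\ph^t(z_S,0))\,dt\,,
\]
and $0<\pa_{I_j}E\le2j^5$ by Proposition \ref{prop:path}$(d)$. The finite gap potentials involved lie in a compact subset of $C^\infty_0$, so
$\|X(\ph^t(z_S,0))\|_{40}\lesssim\mu\rho^{-42}$. Therefore
\[
|\mD^{(1)}(w-\Pi w)|\lesssim\sigma J^{-38}\mu\rho^{-42}\le\mu\rho^{450}\,.
\]
For the quadratic part,
\[
|\mD^{(2)}(w)-\mD^{(2)}(\Pi w)|\lesssim\mu\rho^{-7}\|w\|_1\|w-\Pi w\|_1\le\mu\rho\|w\|_2^2\le\delta\|w\|_2^2\,.
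\]
The polynomial $\mD^{(1)}(\Pi w)+\mD^{(2)}(\Pi w)$ consists of multiples of the monomials $w^\tm$, each of which is $O(\mu\rho^{-6}\sigma)$, and of the $|w_j|^2$.
The sum of the latter terms is the quadratic part of the average of $\mD(z_S,\Pi w)$ over the normal angles. In this average the terms $j>d$ of the last sum in \eqref{Dform} vanish.
For $j\le d$ we have $\pa_{I_j}F=O(\|w\|_2^2)$, and $\pa_\theta W(z_S,0)=O(\delta)$ by Lemma \ref{lem:W}. So these terms are $O(\delta\|w\|_2^2)$.
\end{proof}

\subsection{Discs}

The distance between two subspaces of $\R^d$ is the norm of the difference of their orthogonal projectors.

\begin{definition}
A {\sc disc at step $n$} is a map $\iota$, defined on $\{y\in Y:|y|\le\rho^{3/4}\}$ and smooth with values in every $h^m$, where $Y\subset\R^d$ is a subspace at distance at most $\rho$ from $V(I^n)$, such that
\begin{gather}
\|\iota-z^n\|_{C^1(h^1)}+\|\iota-z^n\|_{C^2(h^0)}\le\sigma\,,\qquad\|\pa_yI(\iota)\|_{\ell^1}\le\mu^2\,,\label{D1}\\
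H_0(\iota)=H_0(I^n)\,,\quad P(\iota)=P(I^n)\,,\quad|\alpha(\iota)-\alpha^n|\le2\delta\,,\quad F(\iota)\le\sigma^2/2\,.\label{D2}
\end{gather}
\end{definition}

By Proposition \ref{prop:path}$(d)$ a disc takes values in $\mU_n$. By \eqref{twist} and Lemma \ref{lem:W}, the maps $\mH_n$ and $\mH_n(y)$ are isomorphisms from $Y$ onto $K(I^n)^\perp$ with uniformly bounded inverses.

\begin{lemma}\label{lem:disc}
If $\iota$ is a disc at step $n$, then $\|\pa_y\Sigma\iota\|_1+\|\pa_y^2\Sigma\iota\|_0\lesssim1$, and
\be\label{C1kick}
I(\Sigma\iota(y))=I(\iota(y))-\pa_\theta W(z^n(y))+O(\mu\rho^{-3}\sigma)\qquad\text{in }C^1(\ell^1)\,.
\ee
\end{lemma}

\begin{proof}
Let $v$ be the solution associated with $\iota(y)$. A first derivative $\dot v$ of $v$ with respect to $y$ solves $\dot v_t+\dot v_{xxx}=\pa_x(\mathcal V\dot v)$, where $\mathcal V=6v+g''(v)$ is bounded in $H^2$. The identities
\[
\frac d{dt}\int\dot v^2=\int\mathcal V_x\dot v^2\,,\qquad\frac d{dt}\int\dot v_x^2=\int3\mathcal V_x\dot v_x^2+2\mathcal V_{xx}\dot v\dot v_x
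\]
show that $\dot v$ is bounded in $H^1$. A second derivative solves the same equation with the source $\pa_x((6+g'''(v))\dot v_1\dot v_2)$, which is bounded in $L^2$. So it is bounded in $L^2$. This proves the first claim.

It follows that $\|\pa_yX(\Phi(v))\|_0\lesssim\mu\rho^{-3}$, and so $\|\pa_y(Z(t)-\iota)\|_0\lesssim\mu\rho^{-3}$. With \eqref{Zz} and \eqref{D1}, the finite gap solution $v^0:=\Psi(\ph^tz^n(y))$ satisfies
\[
\|v-v^0\|_{H^1}+\|\pa_y(v-v^0)\|_{L^2}\lesssim\sigma\,.
\]
Thus we can replace $v$ by $v^0$ in \eqref{Idot}, and in its $y$-derivative, with an error $O(\mu\rho^{-3}\sigma)$. This gives the tangential components of \eqref{C1kick}.
For $j>d$ we use $\dot I_j=2\,\mathrm{Re}(\bar z_jX_j)$. The normal part of $z=\Phi(v)$ and its $y$-derivative are $O(\sigma)$ in $h^0$, while $X$ and $\pa_yX$ are $O(\mu\rho^{-3})$ in $h^0$. We conclude by the Cauchy-Schwarz inequality.
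\end{proof}

\begin{lemma}\label{lem:steer} {\bf (Steering)}
Let $n\le n_*$, let $Y$ be at distance at most $\rho$ from $V(I^n)$, and let $|\bar\alpha-\alpha^n|\le\delta$. There is a ball $B\subset\{y\in Y:|y|\lesssim\rho^{7/8}\}$, depending only on $n,Y,\bar\alpha$, with the following property.
For every disc $\iota$ at step $n$, defined over $Y$, with $|\alpha(\iota)-\bar\alpha|\le\mu^2$, we have
$|\alpha(\Sigma\iota(y))-\alpha^{n+1}|\le\delta$ on $B$, and $\alpha(\Sigma\iota(y))$ is good outside a subset of $B$ of relative measure $O(\mu)$.
\end{lemma}

\begin{proof}
Let $\mathcal A:=d\alpha(I^n)\mH_n:Y\to\R^{d-2}$. By \eqref{twist} it has a uniformly bounded inverse. By \eqref{D1} and Lemmata \ref{lem:W}, \ref{lem:disc},
\[
\alpha(\Sigma\iota(y))=\bar\alpha+\mu\mathcal Ay+O(\mu\rho)\,,\qquad\pa_y\,\alpha(\Sigma\iota(y))=\mu\big(\mathcal A+O(\rho^{1/4})\big)\,.
\]
Let $B$ have center $\mu^{-1}\mathcal A^{-1}(\alpha^{n+1}-\bar\alpha)=O(\rho^{7/8})$, and radius a small constant times $\rho^{7/8}$. The first claim follows.
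The map $y\mapsto\alpha(\Sigma\iota(y))$ is injective on $B$ with Jacobian $\gtrsim\mu^{d-2}$, so the second claim follows from Lemma \ref{lem:good}.
\end{proof}

\section{The iteration}\label{sec:iter}

Theorem \ref{thm:diff} is a consequence of the following inductive statement.

\begin{theorem}\label{thm:iter}
There is $C_1>0$ such that, for $\rho$ small and $F_n:=\rho\sigma^2(1+2C_1\delta)^n$, the following holds. For all $0\le n\le n_*$ there are a disc $\iota_n$ at step $n$, with $\iota_0=z^0|_{V(I^0)}$, and a point $y_n$ of its domain,
$|y_n|\le\rho^{3/4}/2$, such that:
\begin{itemize}
\item[$(\mathcal P1)_n$] $F(\iota_n)\le F_n$ on the whole disc, and $\mD(\iota_n(y_n))\le C_1\delta F_n$.
\item[$(\mathcal P2)_n$] $\alpha(\Sigma\iota_n(y_n))$ is good and lies within $\delta$ of $\alpha^{n+1}$.
\item[$(\mathcal P3)_n$] If $n\ge1$, for each $y$ there are $y'$, $\bar x\in\R$, $\bar t>2\tau$ such that
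$\iota_n(y)=e^{\ii\bar x\bj}\ph^{\bar t}\,\Sigma\iota_{n-1}(y')$, and $\ph^t\Sigma\iota_{n-1}(y')$ does not collide for $\tau\le t\le\bar t-\tau$.
\end{itemize}
\end{theorem}

\begin{proof}
Whatever the value of $C_1$, for $\rho$ small we have $\rho\sigma^2\le F_n\le\rho^{1/2}\sigma^2$ for all $n\le n_*+1$. Only these two bounds are used below, so the implicit constants do not depend on $C_1$. Note also that
\be\label{slack}
\mu^2\rho^{-16}\le\mu\rho^{450}=o(\delta F_n)\,.
\ee
For $n=0$ we have $F(\iota_0)=0$ and $\mD(\iota_0)=0$, and Lemma \ref{lem:steer} provides $y_0$. Assume now that $\iota_n$, defined over $Y$, and $y_n$ are given, with $n<n_*$.

\smallskip
{\sc Step 1:} {\it the state after the collision.}
Let $z^+=(z_S^+,w^+):=\Sigma\iota_n(y_n)$. Denote by $I^+,\om^+,\alpha^+$ its actions, frequencies and frequency ratios, and by $\theta^+=O(\rho^{3/4})$ its tangential angles.
By Lemma \ref{lem:D}$(i)$, $(\mathcal P1)_n$ and \eqref{slack},
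\be\label{Fnext}
F(\Sigma\iota_n(y'))\le F_n+C_1\delta F_n+O(\mu^2\rho^{-9})\le F_{n+1}\qquad\text{for }|y'-y_n|\le\mu^2\,.
\ee
In particular $\|w^+\|_2^2\le2F_{n+1}$. Since $(H_0,P,\alpha)$ are local coordinates, \eqref{D2} and $(\mathcal P2)_n$ give
\be\label{Inext}
|I_S^+-I^{n+1}|\lesssim\delta+\|w^+\|_2^2\lesssim\sigma^2\,.
\ee
Let $G:=\mu^{-1}\pa_y[\om(\Sigma\iota_n)](y_n):Y\to\ell^2$. By \eqref{C1kick} and \eqref{D1},
\be\label{G}
G=D\om(I^n)\,\mH_n(y_n)+O(\rho^{-3}\sigma)\,.
\ee
Hence its tangential part $G_S$ is an isomorphism, with bounded inverse, onto a subspace $Y'$ at distance $O(\rho^{-3}\sigma)$ from $V(I^n)$.
So $Y'$ is within $\rho$ of $V(I^{n+1})$, and $\R^d=Y'\oplus\R\om_S^+\oplus\R\bj_S$, uniformly. Set $\Gamma:=GG_S^{-1}:Y'\to\ell^2$, so that $(\Gamma y)_S=y$.

For $j>d$ define $\beta_j^+\in\R^d$ by
\[
\beta_j^+\cdot\om_S^+=\om_j^+\,,\qquad\beta_j^+\cdot\bj_S=j\,,\qquad\beta_j^+\cdot y=(\Gamma y)_j\quad\forall y\in Y'\,.
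\]
By \eqref{beta} and \eqref{G}, $\beta_j(I^n)$ solves this system up to errors $O(j^3\rho^{-3}\sigma)$. Thus $|\beta_j^+-\beta_j(I^n)|\lesssim\rho^{173}$ for $j\le J$.
By \eqref{mel}, for all $\tm\in\mathcal M$ the vector $\beta_\tm^+:=\sum\tm_j\beta_j^+$ satisfies the hypotheses of Lemma \ref{lem:equi}.

\smallskip
{\sc Step 2:} {\it a new disc for each $l\in\mB^*(\alpha^+)$.}
Decompose
\be\label{dec}
2\pi l-\theta^+=\xi_l+t_l\om_S^++x_l\bj_S\,,\qquad\xi_l\in Y'\,.
\ee
Since $l=T(\om_S^+-\om_1^+\bj_S)/\nu_d^++O(L)$, we have $\xi_l=O(L)$ and $t_l=2\pi T/\nu_d^++O(L)$. For $y\in Y'$, $|y|\le\rho^{3/4}$, define
\[
\zeta_l(y):=\Sigma\iota_n\big(y_n+(\mu t_l)^{-1}G_S^{-1}(\xi_l+y)\big)\,,\qquad\iota^l(y):=e^{\ii x_l\bj}\ph^{t_l}\zeta_l(y)\,.
\]
The argument of $\iota_n$ is within $O(L/(\mu T))=O(\mu^6)$ of $y_n$. By Lemma \ref{lem:disc}, $\zeta_l-z^+=O(\mu^6)$ in $C^1(h^1)\cap C^2(h^0)$.
The same lemma shows that $\om(\Sigma\iota_n)$ has bounded second derivatives in $\ell^2$. As $T(L/(\mu T))^2=\mu^3$, Taylor's formula gives
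\[
t_l\,\om(\zeta_l(y))=t_l\om^++\Gamma(\xi_l+y)+O(\mu^3)\qquad\text{in }C^2(\ell^2)\,.
\]
Rotations of the phases are isometries of every $h^m$. Therefore
\be\label{flat}
\iota^l=\tilde\iota^{\,l}+O(\mu^3)\ \text{ in }C^1(h^1)\cap C^2(h^0)\,,\qquad\tilde\iota^{\,l}(y):=e^{\ii(x_l\bj+t_l\om^++\Gamma\xi_l+\Gamma y)}z^+\,.
\ee
By \eqref{dec} and the definition of $\beta_j^+$,
\be\label{phases}
\tilde\iota^{\,l}_S(y)=e^{\ii y}\sqrt{I_S^+}\,,\qquad\tilde\iota^{\,l}_j(y)=e^{2\pi\ii\beta_j^+\cdot l}\,e^{\ii\beta_j^+\cdot(y-\theta^+)}\,w_j^+\,,\quad j>d\,.
\ee
By \eqref{Inext}, and since $\Gamma$ is bounded, $\tilde\iota^{\,l}-z^{n+1}=O(\rho^{1/4}\sigma)$ in $C^2(h^1)$. Moreover $\iota^l$ and $\zeta_l$ have the same actions. Thus $\iota^l$ is a disc at step $n+1$,
with $|\alpha(\iota^l)-\alpha^+|\le\mu^2$, and $F(\iota^l)\le F_{n+1}$ by \eqref{Fnext}.

\smallskip
{\sc Step 3:} {\it if $l$ is free, $\iota^l$ satisfies $(\mathcal P3)_{n+1}$.}
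The reduced angles of $\ph^t\zeta_l(y)$ are affine in $t$. They are $O(\rho^{3/4})$ at $t=0$ and, by \eqref{dec}, they equal $2\pi l+O(\rho^{3/4})$ at $t=t_l$.
If there is a collision at some $t\in[\tau,t_l-\tau]$, then by \eqref{zone} $(t/t_l)\,l=p+O(\sqrt\rho)$ for an integer vector $p$. Since $l_d/t_l\gtrsim1$, the integer $k:=p_d$ satisfies $0<k<l_d$.
Since $|l|\lesssim l_d$, we get $kl/l_d=p+O(\sqrt\rho)$. So $l$ is not free.

\smallskip
{\sc Step 4:} {\it choice of $l$ and $y_{n+1}$.}
Let $B\subset Y'$ be the ball given by Lemma \ref{lem:steer} for $(n+1,Y',\alpha^+)$. It does not depend on $l$.
Choose $(l,y)$ uniformly at random in $\mB^*(\alpha^+)\times B$. Let $\mathcal E$ be the event that $l$ is free and $\alpha(\Sigma\iota^l(y))$ is good.
Since $\alpha^+$ is good, Lemmata \ref{lem:equi} and \ref{lem:steer} show that $\mathcal E$ has probability $1-O(\mu)$.

By \eqref{flat} and Lemma \ref{lem:D}$(i)$, $\mD(\iota^l(y))=\mD(\tilde\iota^{\,l}(y))+O(\mu^3)$. We expand the last term by Lemma \ref{lem:D}$(ii)$.
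By \eqref{phases}, for fixed $y$ the term with character $\tm$ depends on $l$ only through the factor $e^{2\pi\ii\beta_\tm^+\cdot l}$. By Lemma \ref{lem:equi} its average over $l$ is $O(\mu^2)$. Hence, using \eqref{slack},
\[
\mathbb E\big[\mD(\iota^l(y))\big]\lesssim J^2\mu^2+\delta\|w^+\|_2^2+\mu\rho^{450}\lesssim\delta F_{n+1}\,.
\]
As $|\mD|\lesssim\mu\rho^{-5}$, conditioning on $\mathcal E$ changes this expectation by $O(\mu^2\rho^{-5})=o(\delta F_{n+1})$. So there is $(l,y)\in\mathcal E$ with $\mD(\iota^l(y))\le C\delta F_{n+1}$,
where $C$ does not depend on $C_1$, $n$ or $\rho$. We take $C_1:=C$, $\iota_{n+1}:=\iota^l$ and $y_{n+1}:=y$. Then $(\mathcal P1)_{n+1}$-$(\mathcal P3)_{n+1}$ hold.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{thm:diff} concluded.}
Let $g$ be as in \eqref{defg}. For $\rho$ small it is supported in $(M_*-\e,M_*+\e)$, and $\|g\|_{C^{q+5}}\lesssim\rho^5$.

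Start from $\bar y_{n_*}:=0$ and apply $(\mathcal P3)_n$ backwards. This yields points $\bar y_n$, $0\le n\le n_*$.
By the definition of $\Sigma$, the flow of \eqref{SL} carries $\Psi(\ph^{-\tau}\iota_n(\bar y_n))$ to $\Psi(\ph^\tau\Sigma\iota_n(\bar y_n))$.
It then coincides with the KdV flow, because there are no collisions, until it reaches a translate of $\Psi(\ph^{-\tau}\iota_{n+1}(\bar y_{n+1}))$.
Since \eqref{SL} commutes with translations, we obtain a single smooth solution $v$ which starts at the finite gap potential $\Psi(\ph^{-\tau}z^0(\bar y_0))$ and goes through all the collisions.
We stop it in the middle of the last one.

By \eqref{Zz}, \eqref{D1} and $(\mathcal P1)_n$, this solution is bounded in $H^2$ uniformly in $\rho$, and it stays within $O(\sigma)$ in $H^1$ of the tori with actions $I^n$.
Its final value is within $O(\sigma)$ in $H^1$ of a translate of $\Psi(\sqrt{I(1,\lm)})$. By interpolation these distances tend to $0$ in $C^1$ as $\rho\to0$.
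Thus Proposition \ref{prop:path}$(a)$ gives $(ii)$ and $(iii)$.

Finally we extend $v$ backwards for the time $t_0-\tau$, which does not depend on $\rho$. By \eqref{approx}, and since $\bar y_0=O(\rho^{3/4})$, on this interval the distance in $H^{q+1}$ between $v$ and the KdV solution
$\Psi(\ph^t\sqrt{I^0})$, $-t_0\le t\le-\tau$, tends to $0$. So $(ii)$ still holds and, after a shift of the time origin, $(i)$ follows from the last statement of Proposition \ref{prop:path}$(a)$. \qed

\end{document}
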